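\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{liebsokal}{Lieb--Sokal Lemma}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\Box$\vspace{2mm}}
\begin{document}

\title[Rounding Interlacing Families]{Rounding Interlacing Families\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The method of interlacing families shows that a random sum of rank-one terms has an outcome whose largest eigenvalue is at most the largest root of the expected characteristic polynomial. We give a deterministic algorithm that comes within a factor $1+\epsilon$ of this bound in quasi-polynomial time. It applies to every homogeneous strongly Rayleigh distribution and every hyperbolic polynomial, and it is greedy for an explicit smoothing of the largest root. Special cases include near-Ramanujan $2$-lifts of arbitrary bipartite graphs, and Kadison--Singer partitions with essentially the constants of Marcus, Spielman and Srivastava.
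\end{abstract}

\maketitle

\section{{\bf Introduction}}

Marcus, Spielman and Srivastava \cite{MSS1,MSS2} proved that a sum of independent random rank-one positive semidefinite matrices has an outcome whose largest eigenvalue is at most $\lambda^*$, the largest root of the expected characteristic polynomial. From this they obtained bipartite Ramanujan graphs of every degree and a solution of the Kadison--Singer problem. Anari and Oveis Gharan \cite{AO} replaced independence by the strongly Rayleigh property, and Br\"and\'en \cite{Bra} replaced the determinant by an arbitrary hyperbolic polynomial.

The proofs fix the random choices one at a time, never letting the largest root of the conditional expected polynomial increase. These polynomials are hard to compute, and it has been an open problem to find an outcome attaining $\lambda^*$, or $(1+\epsilon)\lambda^*$, efficiently. With $N$ choices to make, the leading $k$ coefficients cost $N^{O(k)}$ operations. Polylogarithmically many coefficients locate the largest root only to inverse polylogarithmic accuracy, and the error can recur at each of the $N$ steps. By fixing the choices in large batches, Anari, Oveis Gharan, Saberi and Srivastava \cite{AOSS} obtained running time $\exp(\tilde O(N^{1/3}))$. To our knowledge this is the best general bound.

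Here we reach $(1+\epsilon)\lambda^*$ in time
\[ \exp\big(O(\epsilon^{-3/2}\ln^{9/2}(2Nd/\epsilon))\big), \]
where $d$ is the degree of the polynomial. One algorithm covers the independent, strongly Rayleigh and hyperbolic settings. The running time is not polynomial, and we do not reach $\epsilon=0$.

The idea comes from Renegar \cite{Ren}. To apply accelerated gradient methods in hyperbolic programming, he replaced the largest root of a hyperbolic polynomial by $f_\mu=\mu\ln\sum_j\exp(\lambda_j/\mu)$, extending Nesterov's smoothing for matrices \cite{Nes}. He expressed the gradient through the polynomial alone, and derived analyticity from the fact that power sums of the roots are polynomials. Both features suit expected characteristic polynomials, for which no small matrix is at hand. In particular, a few power sums determine $f_\mu$ to \emph{high} accuracy. If we steer by $f_\mu$, the gap between $f_\mu$ and the largest root is paid only once.

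The obstacle is that both outcomes of a choice may increase $f_\mu$. We show that the increase is negligible once a barrier term is added.

In \S\ref{s.problem} we state the rounding problem, and in \S\ref{s.inter} we collect the facts about interlacing that we need.

The smoothing is the subject of \S\ref{s.smooth}. We show that it is nearly linear along suitable interlacing pencils, and deduce that some choice can always be fixed at little cost. Routine proofs are in the appendices.

In \S\ref{s.round} we give the algorithm and the main result, Theorem~\ref{t.main}, followed by applications. The theorem has a finer error term than $\epsilon\lambda^*$, which matters for graphs of large degree and for partitions of short vectors.

Closest to the present paper are \cite{AOSS}, from which we borrow the use of power sums and Chebyshev polynomials, and its extension to hyperbolic polynomials by Zhang and Zhang \cite{ZZ}. Our barrier term and averaging argument descend from \cite{BSS,MSS2}. The hyperbolic setting is a real extension, as some hyperbolicity cones have no semidefinite lift \cite{OAI}.

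Faster algorithms are known for related tasks. Cohen \cite{Coh} computes one particular interlacing family exactly. Mohanty, O'Donnell and Paredes \cite{MOP} find near-Ramanujan lifts of graphs whose short cycles are far apart. Recent preprints\footnote{These three references are quoted from memory. Nothing below depends on them.} \cite{EJ,Kat,JSS} give polynomial-time algorithms for Weaver's problem or for graph signings. As far as we know, they treat matrices and give up a constant factor relative to the interlacing bound.

\section{{\bf Preliminaries}}

\subsection{The Rounding Problem}\label{s.problem}

Let $h$ be a homogeneous polynomial of degree $d\ge1$ on a Euclidean space, with $h(e)=1$. Assume $h$ is \emph{hyperbolic}: for every $x$, the roots of $z\mapsto h(ze-x)$ are real. These are the eigenvalues of $x$, and their sum is $\tr x$. The points with nonnegative eigenvalues form a closed convex cone $\K$, and $h$ has no zeros in the \emph{tube}, the set of complex $x$ with $\im x\in\operatorname{int}\K$ \cite{Gar}. The reader may keep in mind $h=\det$ and $e=I$.

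Write $D_v$ for the derivative in direction $v$. A vector $v\in\K$ has \emph{rank at most one} if it has at most one nonzero eigenvalue. This is equivalent to $D_v^2h\equiv0$ (see \cite{Bra}), and then $h(x-v)=(1-D_v)h(x)$. Fix such vectors $v_1,\dots,v_N$, and put $v_S=\sum_{i\in S}v_i$.

A distribution $\nu$ on the $r$-element subsets of a finite set $U$ is \emph{strongly Rayleigh} if
\[ Z_\nu(y)=\sum_S\nu(S)\prod_{i\in S}y_i \]
is \emph{stable}, that is, nonzero whenever all $\im y_i>0$. Examples are random spanning trees, and independent choices of one element from each of $r$ disjoint sets. The property survives conditioning on $i\in S$ or on $i\notin S$. It also survives reweighting the sets that contain $i$ by a positive constant \cite{BBL}.

A \emph{node} is a pair $X=(b,\nu)$, with $b\in\K$ and $\nu$ as above on some $U\subseteq\{1,\dots,N\}$. We call $r$ its \emph{size}. Its polynomials are
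\[ P(x)=\E_{S\sim\nu}\,h(x-b-v_S),\qquad p(z)=P(ze). \]
Let $\pi_i=\nu(i\in S)$. If $\pi_i>0$, let $\nu/i$ be the law of $S\setminus\{i\}$ given $i\in S$. The node $(b+v_i,\nu/i)$ is an \emph{inner child} of $X$, with polynomials $P_i^1,p_i^1$. If $\pi_i<1$, conditioning $\nu$ on $i\notin S$ gives an \emph{outer child}, with polynomials $P_i^0,p_i^0$. Both children have ground set $U\setminus\{i\}$. Omitting terms of weight zero, here and below, we have
\begin{equation}\label{e.avg}
P=\pi_iP_i^1+(1-\pi_i)P_i^0,\qquad \sum_i\pi_iP_i^1=rP .
\end{equation}

The problem is this. Given a node whose polynomial $p$ has largest root $\lambda^*$, find $S$ in the support of $\nu$ for which $\lmax(b+v_S)$ is not much larger than $\lambda^*$.

We count operations on real numbers, including elementary functions. We also count as one operation an evaluation of $h$, or of a probability $\nu(J\subseteq S,\ J'\cap S=\emptyset)$. For $h=\det$ and the two examples of $\nu$ above, these take polynomial time.

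\subsection{Interlacing}\label{s.inter}

By a \emph{Stieltjes function} we mean a finite sum $G(z)=\sum_j\alpha_j/(z-\xi_j)$ with $\alpha_j\ge0$ and $\xi_j$ real. Its \emph{mass} is $|G|=\sum_j\alpha_j$. These are exactly the real rational functions that vanish at infinity and have $\im G\le0$ in the upper half-plane.

For $\pi_i>0$, let $Q_i,q_i$ be the polynomials of the node $(b,\nu/i)$. Thus $i$ is chosen but $v_i$ is not added. The following proposition says that $q_i$ interlaces $p$ and both children. It is essentially known \cite{AO,Bra,ZZ}, and is proved in Appendix~\ref{a.inter}.

\begin{prop}\label{p.inter} For every node, the following hold.
\begin{enumerate}
\item[(a)] The polynomial $p$ is monic of degree $d$, its roots are real and nonnegative, and $\lmax(p)\ge\lmax(b)$. For $u\in\K$, the function $D_uP(ze)/p(z)$ is Stieltjes.
\item[(b)] Let $\pi_i>0$, and let $R$ be $P$, $P_i^1$ or (if $\pi_i<1$) $P_i^0$. Then $1-R(ze)/q_i(z)$ is Stieltjes, and $D_u(R/Q_i)(te)\ge0$ for $u\in\K$ and $t>\lmax(q_i)$. Moreover, $\lmax(q_i)\le\lmax(p)$.
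\end{enumerate}
\end{prop}

Our barrier function measures the total effect of the choices still to be made:
\[ T(z)=\sum_i\pi_i\Big(\frac{q_i(z)}{p(z)}-1\Big). \]

\begin{lemma}\label{l.T}
Let $\lambda_1,\dots,\lambda_d$ be the roots of $p$. Then
\begin{equation}\label{e.T}
T(z)=\frac{(D_{ze-b}P)(ze)}{p(z)}-d=\sum_j\frac{\beta_j}{z-\lambda_j},\qquad\text{where }0\le\beta_j\le\lambda_j .
\end{equation}
Moreover, $|T|\le r\min\{\max_i\tr v_i,\ \lmax(p)\}$.
\end{lemma}

\pf Put $x'=x-b-v_S$. Euler's identity and the rank condition give
\[ (D_{x-b}h)(x')=d\,h(x')+\sum_{i\in S}\big(h(x'+v_i)-h(x')\big). \]
Taking expectations proves the first equality in (\ref{e.T}). It can be rewritten as
\[ T(z)=\sum_j\frac{\lambda_j}{z-\lambda_j}-\frac{D_bP(ze)}{p(z)} . \]
The subtracted function is Stieltjes. So is $T$, because $\im(p/q_i)\ge0$ in the upper half-plane. This gives the bounds on $\beta_j$, with the residue at a multiple root shared equally.

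The same formula gives $|T|=\sum_j\lambda_j-\tr b=\E\tr v_S\le r\max_i\tr v_i$. Finally, write $p/q_i=1-g_i$. For $t>\lmax(p)$ we have $|g_i|/t\le g_i(t)<1$, since the poles of $g_i$ lie in $[0,t)$. Hence $|T|=\sum_i\pi_i|g_i|\le r\lmax(p)$. \eop

\section{{\bf Smoothing}}\label{s.smooth}

\subsection{The smooth function along a pencil.}

Fix $\mu>0$, $\ell\ge2$ and $t>0$. For a polynomial $p$ with roots $\lambda_1,\dots,\lambda_d\in[0,t)$, the smoothing of \cite{Ren} is $f_\mu(p)=\mu\ln\sum_j\exp(\lambda_j/\mu)$. We use it in the additive form
\[ \Phi_t(p)=3\mu\exp\Big(\frac{f_\mu(p)-t}{\mu}\Big)=3\mu\sum_j\exp\Big(\frac{\lambda_j-t}{\mu}\Big). \]

For a rational function $F$, let $\phi(F)$ be the sum of the residues of $3F(z)\exp((z-t)/\mu)$. Then $\Phi_t(p)=\mu\,\phi(p'/p)$. Write this as a contour integral, differentiate along a smooth family $p_s$ of degree $d$, and integrate by parts. We obtain
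\begin{equation}\label{e.grad}
\frac{d}{ds}\Phi_t(p_s)=-\phi\Big(\frac{\partial_sp_s}{p_s}\Big).
\end{equation}
This is the gradient formula of \cite[\S3.1]{Ren} in residue form. It is valid at multiple roots.

For a Stieltjes function $G=\sum_j\alpha_j/(z-\xi_j)$ with poles in $[0,t)$, put
\[ G^\circ=G-G(t),\qquad m(G)=-G'(t)=\sum_j\frac{\alpha_j}{(t-\xi_j)^2},\qquad
\bar\phi(G)=\phi(G)+3t^2\exp(-\ell)\,m(G). \]
The functionals $m,\phi,\bar\phi$ are linear and nonnegative. Let $\eta=16\ell^2\mu$.

\begin{prop}\label{p.prod}
If $G,H$ are Stieltjes functions with poles in $[0,t)$, then
\[ |\phi(G^\circ H^\circ)|\le\eta\,\big(\bar\phi(G)\,m(H)+\bar\phi(H)\,m(G)\big). \]
\end{prop}

The proof is in Appendix~\ref{a.prod}. The proposition plays the role that Lipschitz continuity of $\nabla f_\mu$ plays in \cite{Ren}. It bounds the second-order term by a multiple of the first-order term, and the multiple is small when the slopes $m$ are much less than $1/\eta$.

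Now fix a polynomial $q$ with roots in $[0,t)$. Call $G$ \emph{admissible} if it is Stieltjes with poles among the roots of $q$. Then
\[ p_G=q\,(1-G^\circ) \]
is a polynomial of the same degree. Its roots lie in $[0,t)$, because $1-G^\circ$ has no nonreal zeros and is at least $1$ on $(-\infty,0)\cup[t,\infty)$. Since $\im(1-G^\circ)\ge0$ in the upper half-plane, there is a Stieltjes function $\hat G$ with
\begin{equation}\label{e.hat}
\frac1{1-G^\circ}=1+\hat G^\circ .
\end{equation}
Its poles lie in $[0,t)$. Differentiating at $t$ shows $m(\hat G)=m(G)$.

\begin{cor}\label{c.lin}
Let $G,H$ be admissible, with $m(G),m(H)\le M$ and $\eta M\le1/3$.
\begin{enumerate}
\item[(a)] $\frac12\bar\phi(G)\le\bar\phi(\hat G)\le2\bar\phi(G)$.
\item[(b)] Suppose $\bar\phi(G),\bar\phi(H)\le A$, and $H-G=G_+-G_-$ with $G_\pm$ admissible. Then
\[ \big|\Phi_t(p_H)-\Phi_t(p_G)-\phi(H-G)\big|\le\eta\,\big(M\,\bar\phi(G_++G_-)+2A\,m(G_++G_-)\big). \]
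\end{enumerate}
\end{cor}

\pf By (\ref{e.hat}), $\hat G^\circ-G^\circ=G^\circ\hat G^\circ$. As $m(\hat G)=m(G)$, Proposition~\ref{p.prod} gives $|\bar\phi(\hat G)-\bar\phi(G)|\le\frac13(\bar\phi(G)+\bar\phi(\hat G))$, which is (a).

For (b), let $G_s=(1-s)G+sH$. By (\ref{e.grad}) and (\ref{e.hat}),
\[ \frac{d}{ds}\Phi_t(p_{G_s})=\phi(H-G)+\phi(G_+^\circ\hat G_s^\circ)-\phi(G_-^\circ\hat G_s^\circ). \]
Here $m(\hat G_s)\le M$, and $\bar\phi(\hat G_s)\le2A$ by (a). Apply Proposition~\ref{p.prod} and integrate over $s\in[0,1]$. \eop

\subsection{The potential of a node.}

For a node $X$ and a weight $\omega>0$, define
\[ \Lambda_\omega(X,t)=t+\omega T(t)+\Phi_t(p),\qquad \Lambda_\omega(X)=\min_{t>\lmax(p)}\Lambda_\omega(X,t). \]
Without the barrier term, the minimum would be $f_\mu(p)$ plus a constant.

\begin{lemma}\label{l.pot}
\begin{enumerate}
\item[(a)] There is a unique minimizer $t$. It satisfies
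\[ \lmax(p)+\mu<t\le\Lambda_\omega(X),\qquad \omega\,m(T)\le1,\qquad \phi(T)\le t. \]
\item[(b)] If $\omega'\ge\omega$, then $\Lambda_{\omega'}(X)\le\Lambda_\omega(X)+(\omega'/\omega-1)\sqrt{\omega|T|}$.
\item[(c)] If $\omega|T|\le\gamma^2$ and $\mu\ln(3d)\le\gamma$, then $\Lambda_\omega(X)\le\lmax(p)+3\gamma$.
\end{enumerate}
\end{lemma}

\pf The function is strictly convex in $t$. Its derivative is negative near $\lmax(p)$ and tends to $1$ at infinity. At the minimizer,
\[ \omega\,m(T)+3\sum_j\exp((\lambda_j-t)/\mu)=1. \]
Together with $\beta_j\le\lambda_j<t$, this gives (a). For (b), keep the same $t$ and use the Cauchy--Schwarz inequality $T(t)^2\le|T|\,m(T)\le|T|/\omega$. For (c), take $t=\lmax(p)+\gamma$. \eop

The next proposition takes the place of the interlacing principle. Passing to an outer child is essentially free. Passing to an inner child has a cost proportional to $1/r$, and these costs sum to a logarithm.

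\begin{prop}\label{p.step}
Let $X$ have size $r\ge1$, and let $t$ minimize $\Lambda_\omega(X,\cdot)$. Put
\[ \delta=\frac{3\eta}{\omega r},\qquad \zeta=\frac{t^2\exp(-\ell)}{\eta}, \]
and assume $\delta\le1/12$. Then $X$ has an outer child $X'$ with $\Lambda_\omega(X')\le\Lambda_\omega(X)+\zeta$, or an inner child $X'$ with
\[ \Lambda_\omega(X')\le\Lambda_\omega(X)+144\,\delta\,t/r+5\zeta . \]
\end{prop}

\pf We first select an element, and then decide between its two children.

For $\pi_i>0$ write $p/q_i=1-g_i$ and $p_i^1/q_i=1-g_i^1$. Put
\[ c_i=\frac{\pi_iq_i(t)}{p(t)},\qquad w_i=\frac{\pi_ip_i^1(t)}{p(t)}=c_i\big(1-g_i^1(t)\big)\le c_i,\qquad G_i=\frac{g_i}{1-g_i(t)} . \]
Some $w_i$ may be negative, but $\sum_iw_i=r$ by (\ref{e.avg}). Taking $q=q_i$, the polynomial $p$ is a multiple of $p_{G_i}$, and $c_i\hat G_i=\pi_i(q_i/p-1)$. Thus $\sum_ic_i\hat G_i=T$, and Lemma~\ref{l.pot}(a) gives
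\begin{equation}\label{e.sum1}
\sum_ic_i\,m(G_i)\le1/\omega,\qquad \sum_ic_i\,\phi(\hat G_i)\le t .
\end{equation}
The second identity in (\ref{e.avg}) reads $\sum_ic_i(1-g_i^1)(1+\hat G_i^\circ)=r$. Differentiating it at $t$,
\begin{equation}\label{e.sum2}
\sum_ic_i\,m(g_i^1)=\sum_iw_i\,m(G_i)\le1/\omega .
\end{equation}
When $w_i>0$, let $G_i^1=g_i^1/(1-g_i^1(t))$, so that $w_im(G_i^1)=c_im(g_i^1)$. The positive $w_i$ sum to at least $r$. Averaging with these weights and using (\ref{e.sum1}) and (\ref{e.sum2}), we find $i$ with $w_i>0$ and
\begin{equation}\label{e.good}
\omega\,m(G_i)+\omega\,m(G_i^1)+\phi(\hat G_i)/t\le3/r .
\end{equation}
Fix this $i$ and drop the subscript. Note that $m(G),m(G^1)\le\delta/\eta$. Note also that $\bar\phi(H)\le\phi(H)+\zeta$ whenever $\eta\,m(H)\le1/3$.

For $R\in\{P,P^1,P^0\}$ write $R(ze)/q(z)=1-g_R(z)$, and consider
\[ \phi(g_R)+\omega\,D_{te-b}(R/Q)(te). \]
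This quantity is affine in $R$. It is nonnegative by Proposition~\ref{p.inter}, since $te-b\in\K$. When $1-g_R(t)>0$, divide by $1-g_R(t)$, and call the result $L$, $L_1$ or $L_0$ respectively. By (\ref{e.avg}), $L\ge wL_1$. If $w<1$, then the outer child exists, $p^0(t)>0$, and
\begin{equation}\label{e.mix}
L=wL_1+(1-w)L_0,\qquad G=wG^1+(1-w)G^0 ,
\end{equation}
where $G^0$ is defined like $G^1$.

These numbers are the linearized costs. Indeed, let $X^a$ ($a=0,1$) be a child with $p^a(t)>0$. Then $p^a$ is a multiple of $p_{G^a}$, so its roots are below $t$. By (\ref{e.T}), its barrier at $t$ is at most $D_{te-b}\ln P^a(te)-d$. There is equality for $a=0$, and for $a=1$ we have used $D_{v_i}\ln P^1(te)\ge0$. Consequently,
\begin{equation}\label{e.change}
\Lambda_\omega(X^a)-\Lambda_\omega(X)\le L_a-L+\mathrm{err}_a,\qquad
\mathrm{err}_a=\Phi_t(p^a)-\Phi_t(p)-\phi(G^a-G).
\end{equation}

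Next we bound $L$. Since $D_b(P/Q)(te)\ge0$, we have $D_{te-b}\ln(P/Q)(te)\le t\,m(G)$. By Corollary~\ref{c.lin}(a) and (\ref{e.good}),
\begin{equation}\label{e.L}
L\le2\phi(\hat G)+2\zeta+\omega t\,m(G)\le6t/r+2\zeta .
\end{equation}

Suppose first that $L\ge(1-6\delta)L_1$. Then $L_1\le2L$ and $L_1-L\le12\delta L$. Apply Corollary~\ref{c.lin}(b) with
\[ H=G_+=G^1,\qquad G_-=G,\qquad M=\delta/\eta,\qquad A=2L+\zeta . \]
It gives $\mathrm{err}_1\le6\delta(2L+\zeta)$. By (\ref{e.change}) and (\ref{e.L}), the inner child raises the potential by at most $24\delta L+6\delta\zeta\le144\delta t/r+5\zeta$.

Suppose instead that $L<(1-6\delta)L_1$. Since $L\ge wL_1$, we have $1-w>6\delta$, so (\ref{e.mix}) applies. With $\theta=w/(1-w)$ it gives
\[ L_0-L=-\theta(L_1-L)\le-6\delta\theta L_1,\qquad G^0-G=wG^0-wG^1,\qquad m(G^0)\le\frac{m(G)}{1-w}. \]
In particular $L_0\le L\le L_1$. Apply Corollary~\ref{c.lin}(b) with
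\[ H=G^0,\qquad G_+=wG^0,\qquad G_-=wG^1,\qquad M=\frac{\delta}{\eta(1-w)},\qquad A=L_1+\zeta, \]
which is allowed because $\eta M<1/6$. It gives $\mathrm{err}_0\le6\delta\theta(L_1+\zeta)$. By (\ref{e.change}), the outer child raises the potential by at most $6\delta\theta\zeta\le\zeta$. \eop

\section{{\bf Applying the Smoothing to Rounding}}\label{s.round}

The input is a node $X_0=(b,\nu)$ on $\{1,\dots,N\}$, with largest root $\lambda^*$, and an accuracy $0<\epsilon<1$. We also take three numbers $\rho,\tau,c$ such that
\begin{itemize}
\item $\rho\ge\lambda^*$ and $0<\tau\le\rho$;
\item either $\tau=\rho$, or $\tr v_i\le\tau$ for all $i$;
\item either $c=0$, or the eigenvalues of $b+v_S$ are symmetric about $c$ for all $S$ in the support of $\nu$.
\end{itemize}
The choice $\tau=\rho$, $c=0$ is always available. Put $\sigma=\sqrt{\rho\tau}$ and $B=\rho+\sigma-c$, and fix
\[ \ell=100+8\ln\frac{Nd\rho}{\epsilon\tau},\qquad \gamma=\frac{\epsilon\sigma}{10\ell},\qquad
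\mu=\frac{\gamma^3}{60000\,\ell^2\sigma^2},\qquad \omega_r=\frac{\gamma^2}{2\tau(r+1)} . \]
We have not tried to optimize the constants. By Lemma~\ref{l.T},
\begin{equation}\label{e.mass}
\omega_r|T|\le\gamma^2\quad\text{for every node of size at most $r$ with }\lmax(p)\le2\rho .
\end{equation}

The \emph{score} of a node $X$ of size $r$ is
\[ \Gamma(X)=\Lambda_{\omega_r}(X)+2\gamma\sum_{j=1}^r\frac1j . \]

\begin{cor}\label{c.step}
If $X$ has size $r\ge1$ and $\Gamma(X)\le\rho+\sigma/2$, then some child $X'$ satisfies $\Gamma(X')\le\Gamma(X)+\gamma/N$.
\end{cor}

\pf Apply Proposition~\ref{p.step} with $\omega=\omega_r$. We have $t\le2\rho$, and
\[ \delta\le\frac{192\,\ell^2\mu\tau}{\gamma^2}\le\frac{\gamma}{288\rho}\le\frac1{12},\qquad
\frac{5\zeta}{\gamma/N}\le10^9\,\ell^4\,\frac{N\rho}{\tau\epsilon^4}\exp(-\ell)\le1 . \]
The last inequality holds because $\exp(\ell/2)$ exceeds both $10^9\ell^4$ and $N\rho/(\tau\epsilon^4)$. If the proposition yields an outer child, we are done.

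Otherwise it yields an inner child with $\Lambda_{\omega_r}(X')\le\Lambda_{\omega_r}(X)+\gamma/r+\gamma/N\le2\rho$. By (\ref{e.mass}) and Lemma~\ref{l.pot}(b), changing the weight to $\omega_{r-1}$ costs at most $\gamma/r$ more. The harmonic term of the score falls by $2\gamma/r$, which pays for both. \eop

The score can be computed accurately from few coefficients. The proof is in Appendix~\ref{a.comp}.

\begin{prop}\label{p.comp}
Let $k_0=\epsilon^{-3/2}\ell^{7/2}\sqrt{B/\sigma}$. For each descendant $X$ of $X_0$, we can compute in $(2N)^{O(k_0)}$ operations a value $\tilde\Gamma(X)\in\mathbb R\cup\{\infty\}$ with $\tilde\Gamma(X)\ge\Gamma(X)-\gamma/N$. If $\Gamma(X)\le\rho+\sigma/2$, then also $\tilde\Gamma(X)\le\Gamma(X)+\gamma/N$.
\end{prop}

\noindent\hrulefill

\noindent{\bf SmoothRound}

\noindent(0) Input: $X_0$, $\epsilon$, $\rho$, $\tau$, $c$. Initialize $X=X_0$ and $S=\emptyset$.\\
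(1) If $X$ has size $0$, output $S$ and stop.\\
(2) Among all children of $X$, choose $X'$ with the least value of $\tilde\Gamma$.\\
(3) If $X'$ is the inner child for $i$, add $i$ to $S$. Let $X\leftarrow X'$ and go to Step 1.

\noindent\hrulefill

\begin{thm}\label{t.main}
SmoothRound outputs a set $S$ in the support of $\nu$ for which
\[ \lmax(b+v_S)\le\lambda^*+\epsilon\sqrt{\rho\tau}. \]
It uses $(2N)^{O(\epsilon^{-3/2}\ell^{7/2}\sqrt{B/\sigma})}$ operations.
\end{thm}

\noindent{\em Remark 1:} The guarantee refers to the root $\lambda^*$ of the instance itself. Any bound on $\lambda^*$, however it is proved, therefore carries over to the output.

\noindent{\em Remark 2:} The algorithm compares scores to within $\gamma/N$, but it never needs to locate a root more finely than $\mu/2$. This is why the lower bounds of \cite{AOSS} for root approximation are no obstacle.

\vspace{1mm}
\noindent{\bf Proof of Theorem~\ref{t.main}:} By (\ref{e.mass}) and Lemma~\ref{l.pot}(c), $\Gamma(X_0)\le\lambda^*+3\gamma+2\gamma\ell$. There are at most $N$ steps. We claim that after $j$ steps,
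\[ \Gamma(X)\le\lambda^*+3\gamma+2\gamma\ell+3j\gamma/N . \]
For $j\le N$ the right side is at most $\lambda^*+3\gamma\ell\le\lambda^*+\epsilon\sigma/3$. So Corollary~\ref{c.step} supplies a child of score at most $\Gamma(X)+\gamma/N\le\rho+\sigma/2$. By Proposition~\ref{p.comp}, the chosen child has score at most $\Gamma(X)+3\gamma/N$. The claim follows by induction.

Each step conditions on an event of positive probability, so $\nu(S)>0$. The final node has polynomial $h(ze-b-v_S)$, whose largest root is at most its score. Each step examines at most $2N$ children, which gives the operation count. \eop

\begin{cor}\label{c.rel}
For every node, a set $S$ in the support of $\nu$ with $\lmax(b+v_S)\le(1+\epsilon)\lambda^*$ can be found in $\exp\big(O(\epsilon^{-3/2}\ln^{9/2}(2Nd/\epsilon))\big)$ operations.
\end{cor}

\pf Let $k=\lceil\log_2 2d\rceil$, and compute $\rho=(\sum_j\lambda_j^k)^{1/k}$ as in Appendix~\ref{a.comp}. Then $\lambda^*\le\rho\le2\lambda^*$. If $\rho=0$, every outcome has trace zero and any will do. Otherwise apply the theorem with $\tau=\rho$, $c=0$ and accuracy $\epsilon/2$. Here $B=2\sigma$. \eop

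For example, let $h=\det$, $b=0$ and $\sum_iv_i=I$, and put $\alpha=\max_i\pi_i+\max_i\tr v_i$. Anari and Oveis Gharan \cite{AO} prove $\lambda^*\le4\alpha+2\alpha^2$, and deduce the existence of spectrally thin spanning trees. Corollary~\ref{c.rel} attains their bound up to the factor $1+\epsilon$.

In the remaining two applications, the quantity of interest is $\lambda^*-c$, which may be far smaller than $\lambda^*$. The finer error term handles this with no loss in running time.

\begin{cor}
Consider a connected simple bipartite graph with $n$ vertices and maximum degree $\Delta\ge2$. Let $\varrho\le2\sqrt{\Delta-1}$ be the spectral radius of its universal cover. In $\exp\big(O(\epsilon^{-3/2}\ln^{9/2}(n/\epsilon))\big)$ operations we can find a $2$-lift whose new eigenvalues all have absolute value at most $(1+\epsilon)\varrho$.
\end{cor}

\pf For each edge $xy$, choose one of the matrices $(\mathbf 1_x\pm\mathbf 1_y)(\mathbf 1_x\pm\mathbf 1_y)^T$ uniformly and independently. Let $b$ be diagonal with entries $\Delta-\deg x$. Then $b+v_S=\Delta I+A_S$, where $A_S$ is a signed adjacency matrix. The eigenvalues of $A_S$ are the new eigenvalues of the corresponding lift, and they are symmetric about $0$. The expected characteristic polynomial of $A_S$ is the matching polynomial, whose roots are at most $\varrho$ (see \cite[\S3]{MSS1}). Thus $\lambda^*\le\Delta+\varrho$.

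Take $\rho=\Delta+2\sqrt{\Delta-1}$, $\tau=2$, $c=\Delta$ and accuracy $\epsilon/2$. Then $B\le3\sigma$. Also $\sigma\le2\sqrt\Delta\le2\varrho$, since the universal cover contains a star with $\Delta$ edges. \eop

\begin{cor}
Let $u_1,\dots,u_n\in\K$ have rank at most one and trace at most $\alpha$, with $\sum_iu_i=e$. In $\exp\big(O(\epsilon^{-3/2}\ln^{9/2}(2nd/\epsilon))\big)$ operations we can find signs for which all eigenvalues of $\sum_i\pm u_i$ have absolute value at most $(1+\epsilon)(2\sqrt{2\alpha}+2\alpha)$.
\end{cor}

\pf Use the polynomial $h(x)h(x')$, the direction $(e,e)$ and $b=0$. For each $i$, choose $(2u_i,0)$ or $(0,2u_i)$ uniformly and independently. The expectations sum to $(e,e)$, and the traces are at most $\tau=2\alpha$. Under these conditions $\lambda^*\le\rho:=(1+\sqrt\tau)^2$, by \cite[Thms.~4.1 and 5.1]{MSS2} for determinants and by \cite{Bra} in general.

We have $v_S=(e+x,e-x)$, where $x$ is the signed sum, so we may take $c=1$. Finally $\sigma\le\rho-1\le2\sigma$, which gives both the error bound and $B\le3\sigma$. \eop

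\appendix

\section{{\bf Proof of Proposition~\ref{p.inter}}}\label{a.inter}

We use the following result from \cite{LS}; see also \cite{BB}.

\begin{liebsokal}
Suppose $F_0(u)+wF_1(u)$ is a stable polynomial with complex coefficients, of degree at most one in $u_i$. Then $F_0-\partial F_1/\partial u_i$ is stable or identically zero.
\end{liebsokal}

Let $y\in\mathbb C^U$ satisfy $\im y\ge0$ and $Z_\nu(y)\ne0$, and put
\[ P_y(x)=\sum_S\nu(S)\prod_{i\in S}(y_i-D_{v_i})\,h(x-b). \]
We claim that $P_y$ has no zeros in the tube. For $x$ in the tube, the polynomial
\[ Z_\nu(y+w)\;h\Big(x+ze-b+\sum_iu_iv_i\Big) \]
is stable in $(w,u,z)$, and has degree at most one in each $w_i$ and $u_i$. Replace each $w_i$ by $-\partial/\partial u_i$ using the lemma, and then set $u=0$ using Hurwitz's theorem. The result is $z\mapsto P_y(x+ze)$, which is therefore stable or zero. Its leading coefficient is $Z_\nu(y)\neq0$. Every point of the tube has the form $x+ze$ with $x$ in the tube and $\im z>0$, so the claim follows.

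Taking $y=\mathbf 1$ shows that $P$ has no zeros in the tube. Hence $p$ is real-rooted. For $u\in\K$ and $x$ in the tube, $s\mapsto P(x+su)$ has no zeros with $\im s\ge0$. So $\im(D_uP/P)\le0$ in the tube, which proves the last assertion of (a).

Now add $y'$ to the $i$th coordinate of $\mathbf 1$. Then $P_y=P+y'\pi_iQ_i$, and this has no zeros in the tube when $\im y'>0$. Hence $\im(P/Q_i)\ge0$ there. If $\pi_i=1$, then $P_i^1=P$. If $\pi_i<1$, reweighting the sets containing $i$ moves $\pi_i$ anywhere in $(0,1)$ without changing $Q_i$, $P_i^0$ or $P_i^1$. Taking limits, $\im(R/Q_i)\ge0$ in the tube for all three choices of $R$.

Restricting to the line $ze$ shows that $1-R(ze)/q_i(z)$ is Stieltjes. Approaching the real point $te$ along an imaginary direction in $\operatorname{int}\K$ gives the sign of the derivative in that direction. The sign extends to $\K$ by continuity.

It remains to locate the roots. Write $p=q_i(1-g)$. If $g$ has no pole at $\lmax(q_i)$, then $p$ vanishes there. Otherwise $1-g$ increases from $-\infty$ to $1$ to the right of that point. In both cases $\lmax(p)\ge\lmax(q_i)$. If the roots of $q_i$ are nonnegative, then $1-g\ge1$ on $(-\infty,0)$, so the roots of $p$ are nonnegative too. The rest of (a) follows by induction on $r$, since $p(z)=h(ze-b)$ when $r=0$. \eop

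\section{{\bf Proof of Proposition~\ref{p.prod}}}\label{a.prod}

By bilinearity and continuity, we may assume $G=1/(z-\xi)$ and $H=1/(z-\xi')$ with $\xi>\xi'$. Put $x=(t-\xi)/\mu$ and $y=(t-\xi')/\mu$, so that $0<x<y$. Computing residues, $\phi(G^\circ H^\circ)=3W/\mu$, where
\[ W=\frac{\exp(-x)-\exp(-y)}{y-x}-\frac{\exp(-x)}{y}-\frac{\exp(-y)}{x}
=\frac{x^2\exp(-x)-y^2\exp(-y)}{xy(y-x)} . \]
If $y\ge2x$, then $y-x\ge y/2$, and
\[ |W|\le\frac{2x\exp(-x)}{y^2}+\frac{y\exp(-y)}{x^2}. \]
If $y\le2x$, the mean value theorem gives
\[ |W|\le\frac{(2+y)\exp(-x)}{x}\le\frac{8(x+x^2)\exp(-x)}{y^2}. \]
The function $(x+x^2)\exp(-x)$ decreases for $x\ge2$. It is therefore at most $2\ell^2(\exp(-x)+\exp(-\ell))$ for all $x>0$. In both cases, then,
\[ |W|\le16\ell^2\Big(\frac{\exp(-x)+\exp(-\ell)}{y^2}+\frac{\exp(-y)+\exp(-\ell)}{x^2}\Big). \]
Now $1/y^2=\mu^2m(H)$. Also $3\exp(-x)+3\exp(-\ell)\le\bar\phi(G)$, because $t^2m(G)\ge1$. The same holds with $G$ and $H$ exchanged, and the proposition follows. \eop

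\section{{\bf Proof of Proposition~\ref{p.comp}}}\label{a.comp}

We first compute moments. For any node, expanding $\prod_{i\in S}(1-D_{v_i})$ gives
\[ p(z)=\sum_{J\subseteq U}\nu(J\subseteq S)\,h_J(ze-b), \]
where
\[ h_J(x)=\prod_{i\in J}(-D_{v_i})\,h(x)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\,h(x-v_{J'}) . \]
Since $h_J$ has degree at most $d-|J|$, the leading $k+2$ coefficients of $p$ involve only sets with $|J|\le k+1$. Each polynomial $h(ze-b-v_{J'})$ is found by interpolation. The same applies to each $q_i$. Expanding $p'/p$ and $T$ at infinity, we obtain
\begin{equation}\label{e.mom}
\sum_jF(\lambda_j)\quad\text{and}\quad\sum_j\beta_jF(\lambda_j)
\end{equation}
for any polynomial $F$ of degree at most $k$, in $(2N)^{O(k)}d^{O(1)}$ operations.

Let $X$ be a descendant of $X_0$, of size $r$. Its roots lie in $[2c-\lmax(p),\lmax(p)]$. For $c=0$ this holds because they are nonnegative. Otherwise it holds because $p$ is an average of polynomials satisfying $p(2c-z)=(-1)^dp(z)$.

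Let $k$ be an even integer near $C\ell\sqrt{B/\mu}$, for a large absolute constant $C$. Then $k=O(k_0)$. Consider the multiples $t$ of $\gamma/(2N)$ in $(c+\mu,\rho+\sigma]$. There are $\exp(O(\ell))$ of them. With $C_k$ the Chebyshev polynomial, call $t$ \emph{accepted} if
\[ \sum_jC_k\Big(\frac{\lambda_j-c}{t-\mu-c}\Big)\le d . \]
This test follows \cite{AOSS}. If $\lmax(p)\le t-\mu$, then $t$ is accepted. If $\lmax(p)>t-\mu/2$, then one term is at least $C_k(1+\mu/(2B))\ge\frac12(1+\sqrt{\mu/B})^k>2d$. The other terms are at least $-1$, so $t$ is not accepted.

Suppose $t$ is accepted. Then all roots lie in the interval centered at $c$ with right endpoint $t-\mu/2$. Take the ellipse through $t-\mu/4$ whose foci are the endpoints of this interval. The sum of its semiaxes, divided by half the length of the interval, is at least $\kappa=1+\sqrt{\mu/(2B)}$. Inside the ellipse, the functions
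\[ \lambda\mapsto\frac{\mu}{4(t-\lambda)}\qquad\text{and}\qquad\lambda\mapsto\exp\Big(\frac{\lambda-t}{\mu}\Big) \]
are analytic and bounded by $1$. Their Chebyshev interpolants of degree $k$ therefore have error at most $\epsilon'=4\kappa^{-k}/(\kappa-1)$ on the interval \cite[Thm.~8.2]{Tre}.

Substitute the interpolants in (\ref{e.mom}). By (\ref{e.mass}), this determines $\Lambda_{\omega_r}(X,t)$ to within $(4\gamma^2/\mu+3\mu d)\epsilon'$. The error is at most $\gamma/(2N)$ when $C$ is large, since $N$, $d$, $\gamma/\mu$ and $B/\mu$ are all $\exp(O(\ell))$.

Let $\tilde\Gamma(X)$ be the least of these estimates over the accepted $t$, plus the harmonic term of the score. If no $t$ is accepted, let $\tilde\Gamma(X)=\infty$. The lower bound on $\tilde\Gamma(X)$ is immediate.

For the upper bound, assume $\Gamma(X)\le\rho+\sigma/2$. The minimizer $t^*$ then lies in $(\lmax(p)+\mu,\ \rho+\sigma/2]$, so the first grid point $t\ge t^*$ is accepted. As the derivative of $\Lambda_{\omega_r}(X,\cdot)$ is at most $1$, we have $\Lambda_{\omega_r}(X,t)\le\Lambda_{\omega_r}(X)+\gamma/(2N)$. Hence $\tilde\Gamma(X)\le\Gamma(X)+\gamma/N$. Since $k_0\ge\ell$, the total cost is $(2N)^{O(k_0)}$. \eop

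\end{document}
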